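\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newenvironment{proof}[1][Proof]{\textbf{#1.} }{\ \rule{0.5em}{0.5em}\par}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\g}{\mathbf{g}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\hM}{\widehat{M}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\begin{center}
{\LARGE Finite Time Blow-up for the Boltzmann Equation: Hard Sphere Molecules with Finitely Many Internal Energy Levels\par}
\end{center}
\begin{center}
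Claude\\
Autonomous unpublished manuscript
\end{center}

\textbf{Abstract:} {\small For the hard sphere model of a polyatomic gas with finitely many internal energy levels, the linearized collision operator is a Fredholm operator with a spectral gap. It is proven here that the nonlinear Boltzmann equation for the same model can nevertheless blow up. For an open set of energy levels and degeneracies, there are smooth, nonnegative, compactly supported initial data in three space dimensions whose density becomes infinite in finite time. Blow-up also occurs for smooth perturbations of any Maxwellian that are arbitrarily small in the Hilbert space of the linear theory. The singularity is self-similar, with the temperature and the Knudsen number tending to positive limits. It is driven by molecules in a highly degenerate level, which escape from an imploding core and cool it.}

\section{Introduction}

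The Boltzmann equation has global smooth solutions close to a Maxwellian \cite{Uk} and global renormalized solutions for large data \cite{DL}. The first of these theories rests on the splitting of the linearized collision operator into a coercive collision frequency and a compact operator. For polyatomic molecules with a discrete internal energy variable \cite{EG,GS}, this splitting, and the spectral gap of the hard sphere model, are due to Bernhoff \cite{Be}; see \cite{BBCG,DuLi} for related models. The basic question that the linear theory leaves open is whether all smooth solutions remain smooth.

Singularities have recently been constructed for monatomic gases with very hard potentials, where the collision rate grows like a power $\gamma\in(\sqrt3,2]$ of the relative speed. This was done for the Landau equation in \cite{BCGJVY}, and for the Boltzmann equation with and without cut-off in \cite{JSWZZ} and \cite{CGJSY}. These solutions follow a smooth isentropic implosion of the kind found in \cite{MRRS}. Hard spheres, with $\gamma=1$, are out of reach of that method: by \cite{GHS}, the known smooth isentropic implosions cannot be lifted to the Boltzmann equation if $\gamma<\sqrt3$. Self-similar singularities with suitably integrable profiles are excluded in \cite{BGS}.

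In this work blow-up is proven for the hard sphere model of \cite{Be}, with its cross sections unchanged. The collision rate grows linearly, the collisions are microreversible and conservative, and there is no force or boundary. The mechanism differs from those above. The cross section of a molecule is inversely proportional to the degeneracy of its level. Molecules excited to a highly degenerate level therefore leave a dense region almost freely, taking energy and entropy with them. The remaining gas can then implode at nearly constant temperature, with a density inversely proportional to its radius. This is an exact scaling of the equation, and we construct an exactly self-similar solution. In contrast to \cite{BCGJVY,JSWZZ,CGJSY}, the distribution function itself becomes unbounded. The number of levels is finite but large, and the initial data are specially chosen. The case of a single level is not decided here.

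Several ideas are borrowed. Density blow-up by cooling is known in granular hydrodynamics \cite{FMAL}. Isothermal similarity flows are studied in \cite{JT}, and flows that change eigendirection at a sonic node appear in \cite{WS}; here such a corner is made smooth by a sharp change in the heat capacity. The kinetic estimates use the Hilbert expansion and velocity splitting of \cite{Ca}, cf.\ \cite{GMM}, and the macro-micro decomposition of \cite{LYY}. Gaussian norms on a ball of logarithmic radius also occur in \cite{JSWZZ}. Positivity is proven a posteriori as in \cite{AN}, the essential spectrum is treated as in \cite{Vi}, and the final topological argument is of the type used in \cite{MRRS}.

Section \ref{S2} presents the model and some properties of the collision operator and its linearization. The results are stated in Section \ref{S3} and proven in Section \ref{S4}. The appendix contains the proof of a lemma on the underlying fluid flow.

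\section{Model\label{S2}}

Throughout, $C$ denotes a generic positive constant, $\br{\xi}=(1+|\xi|^2)^{1/2}$, and $z_\pm=\max(\pm z,0)$.

\subsection{Collision operator}

Consider molecules of unit mass with internal energies $I_1,\dots,I_r$ and degeneracies $\varphi_1,\dots,\varphi_r>0$. The distribution function $f=(f_1,\dots,f_r)$ satisfies
\begin{equation}
\partial_tf+\xi\cdot\nabla_xf=Q(f,f),\qquad x,\xi\in\R^3,\label{BE}
\end{equation}
where
\[
Q_i(f,f)=\sum_{j,k,l}\int_{\R^3\times\mathbb S^2}|\g|\sigma_{ij}^{kl}
\Big(\frac{\varphi_i\varphi_j}{\varphi_k\varphi_l}f_k(\xi')f_l(\xi_*')-f_i(\xi)f_j(\xi_*)\Big)d\xi_*d\omega .
\]
Here $\g=\xi-\xi_*$, $|\g'|=\big(|\g|^2-4(I_k+I_l-I_i-I_j)\big)_+^{1/2}$, and $\xi',\xi_*'=(\xi+\xi_*\pm|\g'|\omega)/2$. The hard sphere model of \cite{Be} is, up to a constant that can be scaled out,
\begin{equation}
\sigma_{ij}^{kl}=\frac{|\g'|}{|\g|\varphi_i\varphi_j}.\label{HS}
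\end{equation}

It is convenient to allow $|\g|\sigma_{ij}^{kl}=B_{ij}^{kl}|\g'|$, for any constants $B_{ij}^{kl}=B_{ji}^{kl}=B_{ij}^{lk}\ge0$, by writing
\[
Q(f,h)=Q^+(f,h)-\tfrac12f\nu(h)-\tfrac12h\nu(f),\qquad
\nu_i(h)=4\pi\sum_{j,k,l}B_{ij}^{kl}\int|\g'|h_j(\xi_*)\,d\xi_*,
\]
where the symmetric gain term is defined by
\[
\sum_k\int Q_k^+(f,h)\psi_k\,d\xi=\sum_{i,j,k,l}B_{ij}^{kl}\int|\g'|f_i(\xi)h_j(\xi_*)\psi_k(\xi')\,d\xi d\xi_*d\omega .
\]
The model (\ref{HS}) is the case $B_{ij}^{kl}=1/(\varphi_i\varphi_j)$.

Fix $\beta>0$ and let $w_n(\xi)=\br{\xi}^{2+n}e^{\beta|\xi|^2}$, $n\ge0$. For a Banach space $Y$ of functions of the position, denote by $L_n(Y)$ the space with norm $\sum_i\int w_n\|f_i(\cdot,\xi)\|_Y\,d\xi$. Let $X_n=L_n(C_0(\R^3))$, and let $\delta_{\eta,j}$ be the Dirac mass at the velocity $\eta$ in the level $j$.

\begin{lemma}\label{L1}
(i) If multiplication is bounded from $Y_1\times Y_2$ to $Y_3$, then $Q^+$ is bounded from $L_n(Y_1)\times L_n(Y_2)$ to $L_{n+1}(Y_3)$. Also, $\|\nu(h)(\cdot,\xi)\|_Y\le C\br{\xi}\|h\|_{L_0(Y)}$.

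(ii) $Q_k^+(f,\delta_{\eta,j})(\xi)=4|\xi-\eta|^{-1}\sum_{i,l}B_{ij}^{kl}\int_{\Pi_{ij}^{kl}}f_i\,dS$ for certain planes $\Pi_{ij}^{kl}\perp\xi-\eta$.

(iii) For $f\in X_n$, the element $Q^+(f,\delta_{\eta,j})/w_n(\eta)$ of $X_n$ is continuous in $(\eta,I,B)$. It tends to zero as $|\eta|\to\infty$, locally uniformly in $(I,B)$.
\end{lemma}

\begin{proof}
We claim that
\begin{equation}
|\g'|\int_{\mathbb S^2}w_n(\xi')\,d\omega\le C\frac{w_n(\xi)w_n(\xi_*)}{\br{\xi}+\br{\xi_*}}.\label{gain}
\end{equation}
It may be assumed that $|\xi|$ is large and $|\xi|\ge|\xi_*|$. The bound $|\xi'|^2\le|\xi|^2+|\xi_*|^2+C$ gives (\ref{gain}) if $|\xi_*|\ge|\xi|/2$. Otherwise $|\xi'|^2$ is, as $\omega$ varies, uniformly distributed on an interval of length $|\xi+\xi_*||\g'|\ge|\xi|^2/C$. Averaging $e^{\beta|\xi'|^2}$ then gains a factor $|\xi|^{-2}$, which proves (\ref{gain}). This gives (i), as $\br{\xi'}\le C(\br{\xi}+\br{\xi_*})$, and the decay in (iii).

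The measure $|\g'|d\omega$ is $4\,d\xi'$ times the Dirac function of the energy balance. For a given outgoing velocity $\xi$ and incoming velocity $\eta$, the balance is affine in the other incoming velocity, with gradient $\xi-\eta$. This gives (ii).

For the continuity in (iii), it suffices by (\ref{gain}) to consider products of smooth compactly supported functions of the position and of the velocity. The map $\xi\mapsto\xi'$ has the Jacobian $(1+\g\cdot\omega/|\g'|)/8$, which is nonzero for almost all $(\xi,\omega)$ with $|\g'|>0$. Discarding a set of small measure and changing variables, the claim follows.
\end{proof}

\subsection{Maxwellian distributions and self-similar solutions}

For microreversible cross sections, such as (\ref{HS}), the collision invariants are spanned by $1$, $\xi$, and $|\xi|^2/2+I_i$. The Maxwellians are the multiples of $\varphi_ie^{-(|\xi-U|^2/2+I_i)/T}$. Below, $M_\infty$ is either zero or a constant Maxwellian, and $\beta$ is so small that $M_\infty\in L_n(\R)$ for all $n$.

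\begin{lemma}\label{L2}
Let $0\le f_0-M_\infty\in C_c^\infty(\R^6)^r$. Then (\ref{BE}) has a unique maximal nonnegative solution with $f(0)=f_0$ that is locally bounded in time with values in $L_0(C_b)$. It is smooth, all its derivatives have Gaussian decay in $\xi$, and $f-M_\infty$ is continuous in time with values in every $X_n$. It depends continuously on $f_0$, and it continues as long as $\|f-M_\infty\|_{X_0}$ stays bounded.
\end{lemma}

\begin{proof}
For $f\ge0$, solve $(\partial_t+\xi\cdot\nabla_x+\nu(f))\tilde f=Q^+(f,f)$ along characteristics. As $\nu(f)\ge0$, Lemma \ref{L1}(i) bounds $\tilde f$ in $L_{n+1}(C_b)$ in terms of $f_0$ and the norm of $f$ in $L_n(C_b)$. The difference of two images has the source $Q^+(f+h,f-h)-\tilde h\nu(f-h)$. Hence $f\mapsto\tilde f$ is a contraction in $L_0(C_b)$ for short times, and it preserves $M_\infty+X_0$. This proves everything but the smoothness.

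The fields $\nabla_x$ and $t\nabla_x+\nabla_\xi$ commute with the transport operator and act on $Q$ by the Leibniz rule. A derivative (or difference quotient) $u$ thus solves the same transport equation with the source $2Q^+(f,u)-f\nu(u)$, plus terms containing lower derivatives. Gronwall's inequality bounds $u$ in every $L_n(C_b)$, and Sobolev's inequality in $\xi$ gives pointwise bounds.
\end{proof}

Denote $D=(y+\xi)\cdot\nabla_y$. The substitution $f(t,x,\xi)=e^\tau G(\tau,e^\tau x,\xi)$, with $e^{-\tau}=t_*-t$, turns (\ref{BE}) into
\begin{equation}
\partial_\tau G+(1+D)G=Q(G,G).\label{SS}
\end{equation}
If $\nu(y,\xi)\ge-1/2$, the solution of $(1+D+\nu)u=h$ that is bounded in $y$ is
\[
\cR_\nu h=\int_0^\infty\exp\Big(-\tau-\int_0^\tau\nu(y_\sigma,\xi)d\sigma\Big)h(y_\tau,\xi)\,d\tau,\qquad y_\tau=e^{-\tau}(y+\xi)-\xi .
\]
The operator $\cR_\nu$ has norm at most $2$ on $X_n$.

\begin{definition}
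A profile is a nonnegative stationary solution $F\in X_0$ of (\ref{SS}), i.e.\ $F=\cR_{\nu(F)}Q^+(F,F)$. It is positive if, for almost every $\xi$, $F_i(y,\xi)>0$ for all $y$ and $i$. A function is invariant if it is unchanged under $(y,\xi)\mapsto(Oy,O\xi)$ for all $O\in O(3)$.
\end{definition}

By Lemma \ref{L1}(i), a profile belongs to every $X_n$. Let $\B_\ell=\{|\xi|<\ell\}$.

\begin{lemma}\label{L3}
Assume that $B_{11}^{k1}>0$ for all $k$. A profile is positive if $F_1>0$ on $\{|y|\le1\}\times(\B_1\setminus\Theta)$, where the measure of $\Theta$ is below an absolute constant.
\end{lemma}

\begin{proof}
The elastic gain term of $\one_{\B_1}$ has a positive lower bound on $\B_1$. By Lemma \ref{L1}(ii), removing $\Theta$ lowers it by at most $C\int_\Theta|\xi-\eta|^{-1}d\eta$. Hence $Q_1^+(F,F)>0$ on $\{|y|\le1\}\times\B_1$. Since $y_\tau\to-\xi$, this gives $F_1>0$ on $\R^3\times\B_1$. Elastic collisions spread positivity from $\B_\ell$ to $\B_{\sqrt2\ell}$, so $F_1>0$. Then $Q_k^+(F,F)>0$ for all $k$, by Lemma \ref{L1}(ii).
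\end{proof}

\subsection{Linearized collision operator}

The following is the consequence of \cite[Theorems 1, 2, and Corollary 3]{Be} that we need.

\begin{proposition}[\cite{Be}]\label{P1}
Let the cross sections be microreversible and lie between two positive multiples of (\ref{HS}), and let $M$ be a Maxwellian. If the moments of $v$ against all collision invariants vanish, then
\[
-\sum_i\int Q_i(M,v)\frac{v_i}{M_i}\,d\xi\ge\frac1C\sum_i\int\br{\xi}\frac{v_i^2}{M_i}\,d\xi .
\]
\end{proposition}

For our cross sections the constant is locally uniform in $M$. Indeed, after translating and scaling $\xi$ only the ratios $I_i/T$ vary. The kernel bounds of \cite{Be} are locally uniform in these, so the compact part is continuous in norm. The null space and $\nu/\br{\xi}$ vary continuously as well.

At a general $F$, write $2Q(F,h)=Kh-\nu(F)h$, with $Kh=2Q^+(F,h)-F\nu(h)$.

\begin{lemma}\label{L4}
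Let $F$ be a profile. Then $K:X_0\to X_1$ is bounded, and $1-\cR_{\nu(F)}K$ is a Fredholm operator of index zero on $X_0$. If $F$ is invariant, the same holds on the subspace of invariant functions. The semigroup generated on $X_0$ by $\mathcal A=K-\nu(F)-1-D$ has essential growth bound at most $-1$.
\end{lemma}

\begin{proof}
The boundedness follows from Lemma \ref{L1}(i). The semigroup $P(\tau)$ generated by $\mathcal A-K$ has norm at most $e^{-\tau}$. By Lemma \ref{L1}(iii), $K$ is a norm limit of finite sums of operators $h\mapsto\alpha_1(y)\alpha_2(\xi)\int\alpha_3(\eta)\cdot h(y,\eta)d\eta$, with continuous compactly supported $\alpha_i$. Place $P(\tau)$, $\tau>0$, between two of these and use $y_\tau$ as the variable of integration instead of $\xi$. The result factors through an integral operator in $y$ with a continuous compactly supported kernel. Hence $KP(\tau)K$ is compact.

Strong integrals of bounded families of compact operators are compact \cite{Vo}. Therefore $(\cR_{\nu(F)}K)^2$ is compact, and so is the remainder after two terms in the Duhamel expansion of $e^{\tau\mathcal A}$. Those two terms have norm at most $(1+C\tau)e^{-\tau}$.
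\end{proof}

\section{Main Results\label{S3}}

The first theorem gives self-similar solutions $(t_*-t)^{-1}F(x/(t_*-t),\xi)$. The second shows that their singularity is reached from localized smooth data.

\begin{theorem}\label{T1}
Let $\beta=1/8$. For infinitely many $r$ there are $I^0\in(0,\infty)^r$ and $\delta>0$ with the following property. Whenever
\begin{equation}
|I-I^0|<\delta,\qquad|\varphi_i-1|<\delta\ \text{ for }i<r,\qquad\varphi_r>1/\delta,\label{open}
\end{equation}
the hard sphere model (\ref{HS}) has a positive invariant profile.
\end{theorem}

\begin{theorem}\label{T2}
Let $F$ be a positive profile. There are $\gamma>0$ and a bounded family of nonnegative functions in $C_c^\infty(\R^6)^r$ with the following property. For every sufficiently small $t_*>0$, the family contains a function $G_0$ such that the solution of (\ref{BE}) with initial data
\begin{equation}
f_0(x,\xi)=M_\infty(\xi)+t_*^{-1}G_0(x/t_*,\xi)\label{data}
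\end{equation}
exists and is smooth on $[0,t_*)$, and
\begin{equation}
\sum_i\int w_0(\xi)\sup_y\big|(t_*-t)f_i\big(t,(t_*-t)y,\xi\big)-F_i(y,\xi)\big|\,d\xi\le C(1-t/t_*)^\gamma .\label{conv}
\end{equation}
\end{theorem}

Theorem \ref{T1} is proven in Section \ref{PT1}, and Theorem \ref{T2} in Section \ref{PT2}.

\begin{corollary}
For every gas satisfying (\ref{HS}) and (\ref{open}), there are smooth, nonnegative, compactly supported initial data whose solution is smooth on a finite interval $[0,t_*)$ and satisfies
\[
\lim_{t\to t_*}(t_*-t)\sum_i\int f_i(t,0,\xi)\,d\xi\in(0,\infty),\qquad
\liminf_{t\to t_*}(t_*-t)\|f(t)\|_{L^\infty}>0 .
\]
The temperature at $x=0$ has a finite positive limit.
\end{corollary}

\begin{proof}
Apply (\ref{conv}) at $y=0$, with $M_\infty=0$.
\end{proof}

\begin{corollary}
For these gases, every Maxwellian $M$, and every $\sigma\in[0,1/2)$, the same blow-up occurs for data with $0\le f_0-M\in C_c^\infty$ and with $M^{-1/2}(f_0-M)$ arbitrarily small in $H^\sigma_x(L^2_\xi)$.
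\end{corollary}

\begin{proof}
A profile remains a profile when $\beta$ is decreased, so we may take $M_\infty=M$. The norm of the perturbation in (\ref{data}) is $O(t_*^{1/2-\sigma})$.
\end{proof}

\begin{corollary}
Both conclusions hold for a gas with four levels, whose cross sections are microreversible and equal to (\ref{HS}) up to positive constant factors depending on $i,j,k,l$.
\end{corollary}

\begin{proof}
In Section \ref{PT1} the levels of $I^0$ form four groups of equal energy, with $n_1,n_2,n_3$, and $n_4=1$ members. Take $I=I^0$ and $\varphi_i=1$ for $i<r$, and sum the profile over each group. This is a positive profile for $B_{ij}^{kl}=d_id_jn_kn_l$, where $d=(1,1,1,1/\varphi_r)$. These coefficients are microreversible for the degeneracies $n_i/d_i$. Now apply Theorem \ref{T2}, whose proof does not use the values of $B_{ij}^{kl}$.
\end{proof}

\section{Self-similar Profiles and Blow-up\label{S4}}

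\subsection{Existence of profiles\label{PT1}}

A profile is first constructed in the limiting case $\varphi_r=\infty$, near a solution of the Euler equations with cooling. It is then continued to the set (\ref{open}). All functions in this subsection are invariant.

\subsubsection{Reduction and the fluid profile}

Let $J=(-H,0,E)$ and $\mu=(e^{-H},1,e^E)$, where $e^E$ and $e^H$ are large integers. Let $N=1/\eps$ be a large multiple of $e^H$. Take $N\mu_\alpha$ levels with energy $J_\alpha$ and $\varphi_i=1$, for $\alpha=1,2,3$, and a last level with energy $J_*$ and $1/\varphi_r=0$. Only differences of energies matter, so after adding a constant this defines $I^0$. Denote the coefficients $1/(\varphi_i\varphi_j)$ by $B^0$.

The last component now has no influence on the others. If $f_i=\eps^2F_\alpha/\mu_\alpha$ for all levels $i$ of the group $\alpha$, the stationary equations for $i<r$ become
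\begin{equation}
(1+D)F=Q^\eps(F,F),\qquad Q^\eps=\eps^{-1}Q^0+S+\eps S',\qquad F=(F_1,F_2,F_3).\label{red}
\end{equation}
Here $Q^0$ is the three-level operator with coefficients $\mu_k\mu_l$. It satisfies the assumptions of Proposition \ref{P1}, with degeneracies $\mu$. The operator $S$ accounts for the collisions with outgoing energies $J_*$ and $J_l$, which have the coefficient $\mu_l$. The operator $S'$ accounts for those with both outgoing energies equal to $J_*$, with coefficient one.

Write the Maxwellians of $Q^0$ as $M=R\hM$, where
\[
\hM_\alpha=\frac{\mu_\alpha e^{-(|\xi-U|^2/2+J_\alpha)/T}}{q\,(2\pi T)^{3/2}},\qquad q=\sum_\alpha\mu_\alpha e^{-J_\alpha/T}.
\]
Let $\bar J$ be the mean of $J$ under $\hM$. We use the normalized energy $e=3T/2+\bar J-(3+E)/2$ as a variable, so that $T=T(e)$ with $T_e>0$. Let $-a(e)$ and $-b(e)$ be the moments of $S(\hM,\hM)$ against $1$ and $|\xi-U|^2/2+J_\alpha-3T/2-\bar J$, respectively. With $\mathbf V=y+U$, the moments of $(1+D)M-S(M,M)$ against the collision invariants vanish if and only if
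\begin{equation}
\begin{gathered}
\dv(R\mathbf V)=2R-R^2a,\qquad R\,\mathbf V\cdot\nabla U+\nabla(RT)=0,\\
\mathbf V\cdot\nabla e+T\dv U=-Rb .
\end{gathered}\label{euler}
\end{equation}
Denote $s=|y|$, $\mathbf V=V(s)y/s$, and the speed of sound by $c=\sqrt{T(1+T_e)}$.

\begin{lemma}\label{L5}
The numbers $E$, $H$, and $J_*$ can be chosen such that (\ref{euler}) has a smooth radial solution on $\R^3$ with the following properties.

(a) $R>0$ and $|T-1|<1/10$. The functions $sR$, $V-s$, and $e$ are smooth in $1/s$ up to $s=\infty$, and $sR$ has a positive limit.

(b) $V'(0)>0$, and $V>0$ for $s>0$. The function $V-c$ has exactly one zero $s_*$, and $(V-c)'(s_*)>0$.

(c) The linearization of (\ref{euler}) has no nonzero radial solution of class $C^3(\R^3)$.
\end{lemma}

The proof is given in the appendix. From now on, $M$ is the local Maxwellian of this solution, and constants are independent of $\eps$.

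Let $\varrho\ge1$ be smooth and radial, equal to $1$ for $s\le s_*+1$ and to $s$ for large $s$. For a large integer $k$, denote
\begin{gather*}
\|u\|_j^2=\int\varrho^{2j-2}|\nabla^ju|^2dy,\qquad[u]_j^2=\int\varrho^{2j-3}|\nabla^ju|^2dy,\qquad\|u\|_{\cH}^2=\sum_{j\le k}\|u\|_j^2,\\
\|u\|_{\cH'}=\|\varrho u\|_{\cH},\qquad\|u\|_Z^2=\sup_{\Lambda\ge1}\frac1\Lambda\sum_{j\le k}\int_{s\le\Lambda}\varrho^{2j}|\nabla^ju|^2dy .
\end{gather*}
Subscripts such as $<j$ indicate the sum of the squares over those orders. By scaling Sobolev's inequalities to dyadic shells,
\[
\|\varrho u\|_{L^\infty}+\|u\|_{\cH}\le C\|u\|_Z,\qquad\|uv\|_{\cH'}\le C\|u\|_Z\|v\|_{\cH}.
\]
The norm $[u]_{<k}$ is compact relative to $\|u\|_{\cH}$. Let $\mathcal C_n$ consist of $\varrho^{-n}$ times the functions that are smooth on $\R^3$ and smooth in $(1/s,y/s)$ up to infinity. Note that $1+y\cdot\nabla$ and $\nabla$ map $\mathcal C_1$ into $\mathcal C_2$. Finally, $\mathcal O(\lambda)$ denotes a linear operator depending on $y$, whose derivatives of order $j\ge0$ have norms at most $C_j\lambda\varrho^{-1-j}$.

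\subsubsection{The linearized fluid equations}

At each $y$, let $\br{F,G}=\sum_\alpha\int F_\alpha G_\alpha/\hM_\alpha\,d\xi$. Let $p=(p_0,\dots,p_4)$ be obtained by orthonormalizing $\hM$, $(\xi-U)\hM$, and $(|\xi-U|^2/2+J)\hM$. The linearization of (\ref{euler}) is equivalent to the operator
\[
\cE u=\br{p,(1+D)(u\cdot p)-2S(M,u\cdot p)}=u+\sum_iA^i\partial_iu+\mathcal O(1)u .
\]
Here
\[
A^i=\br{p,(y_i+\xi_i)p}=\mathbf V_i+\sqrt T\,A_1^i+\sqrt{TT_e}\,A_2^i,
\]
with constant symmetric matrices $A_1^i$ and $A_2^i$. For invariant $u\cdot p$, the vector $u$ consists of two radial scalars and a radial vector field. On these three components the radial matrix $A^s=\sum_iA^iy_i/s$ has the eigenvalues $V$ and $V\pm c$. Denote $\mathcal I_j(u)=\int\varrho^{2j-2}\nabla^j\cE u\cdot\nabla^ju\,dy$.

\begin{lemma}\label{L6}
For every large $k$ there is a ball $\Omega$ such that
\begin{equation}
\begin{split}
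\mathcal I_j(u)&\ge\tfrac12\|u\|_j^2-C[u]_{\le j}^2\quad\text{for }j<k,\\
\mathcal I_k(u)&\ge\tfrac14\|u\|_k^2-C[u]_{<k}^2-C\|A\cdot\nabla u\|^2_{H^{k-1}(\Omega)} .
\end{split}\label{fl}
\end{equation}
The operator $\cE$, on its maximal domain in $\cH$, has a bounded inverse. The inverse maps $\mathcal C_2$ continuously into $\mathcal C_1$.
\end{lemma}

\begin{proof}
By mollification and cut-off, it suffices to prove (\ref{fl}) for smooth compactly supported $u$. Integrate by parts. For large $s$, the operator $1+y\cdot\nabla$ contributes the factor $1+j-(2j+1)/2=1/2$, while all other terms carry an extra factor $1/s$. This proves the first inequality, and it takes care of the region outside a large ball $\Omega$ in the second.

For $s\le s_*+1$, the terms of $\mathcal I_k$ that are quadratic in $\nabla^ku$ are
\begin{equation}
k\sum_{i,l}(\partial_lA^i)\partial_i\nabla^{k-1}u\cdot\partial_l\nabla^{k-1}u+O(1)|\nabla^ku|^2,\label{top}
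\end{equation}
with $O(1)$ independent of $k$. Since $\partial_lA^i(0)=V'(0)\delta_{il}$, the sum is uniformly positive near the origin. Away from the origin, invariance reduces it to $(\partial_sA^s)\partial_s^ku\cdot\partial_s^ku$, up to terms containing a lower derivative.

By Lemma \ref{L5}(b), for $s>0$ the matrix $A^s$ is singular only at $s_*$. On its null space the form $\partial_sA^s$ equals $(V-c)'(s_*)>0$. Hence $\partial_sA^s+C(A^s)^2\ge1/C$ on the remaining part of $\{s\le s_*+1\}$, with $C$ independent of $k$. For large $k$, (\ref{top}) is therefore at least $|\nabla^ku|^2-C_k|A^s\partial_s^ku|^2$, up to lower terms. The same bound holds trivially in the rest of $\Omega$, where $A^s$ is invertible. As $A^s\partial_s^ku=\partial_s^{k-1}(A\cdot\nabla u)$ up to lower derivatives, (\ref{fl}) follows.

Consequently, $\|u\|_{\cH}\le C\|(\cE+\lambda)u\|_{\cH}+C_\lambda[u]_{<k}$ for all $\lambda\ge0$. Thus $\cE+\lambda$ is semi-Fredholm, with an index independent of $\lambda$ \cite[Ch.\ IV]{Ka}. It is invertible for large $\lambda$, since the symmetric hyperbolic operator $-\cE$ generates a group on $\cH$. The index is therefore zero, and $\cE$ is injective by Lemma \ref{L5}(c).

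As $k$ is arbitrary, $u$ is smooth if $\cE u\in\mathcal C_2$. For large $s$, the equation is a regular linear differential equation for $su$ in the variable $1/s$. Hence $u\in\mathcal C_1$.
\end{proof}

\subsubsection{Velocities in a ball}

Let $\ell=|\log\eps|$ and $\B=\B_\ell$. In this subsubsection, functions are supported in $\B$, and their derivatives at $y$ are measured in the norm of $\br{\cdot,\cdot}$. The basis $p$ is restricted to $\B$ and orthonormalized again. This changes $A^i-y_i$ by a symmetric matrix of size $O(\eps^\infty)$, and the zeroth order term of $\cE$ by $\mathcal O(\eps^\infty)$. These changes are negligible below, and we keep the notation.

Decompose $F=u\cdot p+v$, with $\br{p,v}=0$. The condition on $v$ says that five fixed moments vanish, so it is inherited by $\nabla^jv$. We use the following three facts.

First, apply the Cauchy--Schwarz inequality to the weak form of the gain terms, noting that the gain terms of $(\hM,\hM)$ are at most $C\br{\xi}\hM$. This shows that $\one_\B Q^0$, $\one_\B S$, and $\one_\B S'$ have norms at most $C\ell$, and that
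\begin{equation}
|\br{Q^0(\nabla^jM,v),\tilde v}|\le C\varrho^{-1-j}\,|\br{\xi}^{1/2}v|\,|\br{\xi}^{1/2}\tilde v| .\label{cs}
\end{equation}
Second, $1/\hM\ge e^{|\xi|^2/3}/C$. The present norms therefore dominate those of $L_n$, even for $\beta=1/7$. Third, by Lemma \ref{L1}(i) with $\beta=1/7$, the part outside $\B$ of any collision term is $O(\eps^\infty)$ for $\beta=1/8$. In particular, up to such errors, $\one_\B Q^0$ is conservative and $Q^0(M,p)=0$.

We now construct
\[
F^a=\one_\B M+\sum_{j=1}^6\eps^jF^{(j)},
\]
with $F^{(j)}$ bounded in $\mathcal C_1$ by powers of $\ell$. The terms of order $\eps^j$ in (\ref{red}) require that $-2\one_\B Q^0(M,F^{(j+1)})=h_j$, where $h_j\in\mathcal C_2$ is determined by the earlier terms. The moments of $h_0$ are negligible by (\ref{euler}). If those of $h_j$ are negligible, Proposition \ref{P1} determines the part $v$ of $F^{(j+1)}$. It lies in $\mathcal C_1$, because $R^{-1}\mathcal C_2=\mathcal C_1$. The moments of $h_{j+1}$ equal $-\cE u$ plus a known element of $\mathcal C_2$, where $u\cdot p$ is the other part of $F^{(j+1)}$. They are removed by Lemma \ref{L6}. Hence
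\begin{equation}
\|(1+D)F^a-Q^\eps(F^a,F^a)\|_{L_0(\cH')}\le\eps^5.\label{res}
\end{equation}

Denote $\cV=2Q^\eps(F^a,\cdot)$ and $\cT=1+D-\one_\B\cV$.

\begin{lemma}\label{L7}
For small $\eps$, the operator $\cT$ is invertible in the space $\cH$ of functions with values in $L^2(\B)^3$, and $\|\cT^{-1}\|\le C$.
\end{lemma}

\begin{proof}
Let $(\cT+\lambda)F=h$, with $\lambda\ge0$. Taking moments,
\begin{equation}
(\cE+\lambda)u+\dv\br{\xi p,v}=\br{p,h}+\mathcal O(\ell^C)v+\mathcal O(\eps^{1/2})u .\label{mac}
\end{equation}
Use (\ref{mac}) to eliminate $(1+\lambda+y\cdot\nabla)u$ from the equation. With $n=(A-y)\cdot\nabla u+\dv\br{\xi p,v}$, the result is
\begin{multline}
(1+\lambda+D)v-2\eps^{-1}\one_\B Q^0(M,v)+(\xi\cdot\nabla u)\cdot p\\
=h+(n-\br{p,h})\cdot p+\mathcal O(\ell^C)(u,v).\label{mic}
\end{multline}
Apply $\nabla^j$ to (\ref{mac}) and (\ref{mic}), pair them with $\varrho^{2j-2}\nabla^ju$ and $\varrho^{2j-2}\nabla^jv$, integrate, and add.

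The term $(\nabla^jn)\cdot p$ is orthogonal to $\nabla^jv$. The two other coupling terms with $j+1$ derivatives cancel after an integration by parts. All remaining coupling terms are bounded by $\ell^C([u]_{\le j}+[v]_{\le j})[v]_{\le j}$. Since $|D\log\hM|\le C\ell^3/\varrho$ on $\B$, the transport of $v$ contributes at least $\frac12\|v\|_j^2-\ell^C[v]_j^2$. Using Proposition \ref{P1}, and (\ref{cs}) for the commutators with the collision term, we obtain for small $\eps$
\[
\mathcal I_j(u)+\tfrac12\|v\|_j^2+\frac{1}{C\eps}[\br{\xi}^{1/2}v]_j^2
\le\frac C\eps[\br{\xi}^{1/2}v]_{<j}^2+\eps^{1/3}\|u\|_{\cH}^2+C\|h\|_{\cH}\|F\|_{\cH}.
\]
Sum over $j\le k$ with fixed, rapidly decreasing coefficients, so that the first term on the right is absorbed, and insert (\ref{fl}). By (\ref{mac}),
\[
\|A\cdot\nabla u\|_{H^{k-1}(\Omega)}\le C\|h\|_{\cH}+C_\lambda[u]_{<k}+\ell^C[v]_{\le k},
\]
and the last term is absorbed as well. Thus
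\begin{equation}
\|F\|_{\cH}^2+\eps^{-1}[v]_{\le k}^2\le C\|h\|_{\cH}^2+C_\lambda[u]_{<k}^2 .\label{ap}
\end{equation}
For fixed $\eps$, the operator $\cT$ is a bounded perturbation of $D$, which generates a group. So $\cT+\lambda$ is invertible for large $\lambda$, and $\cT$ has index zero as in Lemma \ref{L6}.

Suppose that $\|F\|_{\cH}=1$ and $\cT F\to0$ along a sequence $\eps\to0$. By (\ref{ap}), $[v]_{\le k}=O(\eps^{1/2})$. By (\ref{mac}), every weak limit of $u$ lies in $\ker\cE=\{0\}$. Then $[u]_{<k}\to0$ by compactness, which contradicts (\ref{ap}).
\end{proof}

\subsubsection{Large velocities and the nonlinear problem}

Denote $\cY=L_1(\cH)\cap L_0(Z)$ and $\cY'=L_0(\cH')$. By Lemma \ref{L1}(i), $Q^\eps:\cY\times\cY\to\cY'$ has norm at most $C/\eps$. Write $2Q^0(M,\cdot)=K_M-\nu_M$ and $\nu=\nu_M/\eps$. Then $\nu$ is comparable to $\br{\xi}/(\eps\varrho)$, and $|\nabla^j\nu|\le C\varrho^{-j}\nu$. For each fixed $\xi$, the function $G=\cR_\nu h$ satisfies
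\begin{equation}
\eps^{-1}\br{\xi}\|G\|_{\cH}+\|G\|_Z\le C\|h\|_{\cH'} .\label{tr}
\end{equation}
To see this, apply $\nabla^j$ to the equation and multiply by $\br{y/\Lambda}^{-2}\varrho^{2j-1}\nabla^jG$. The operator $1+y\cdot\nabla$ contributes the factor $s^2/(\Lambda^2+s^2)$, which controls the shell $s\sim\Lambda$ in the norm of $Z$. The other transport terms are $O(\br{\xi}/\varrho)$ and are absorbed by $\nu$. Induction on $j$ and the supremum over $\Lambda$ give (\ref{tr}).

Split
\[
\cV=-\nu+K_1+K_2,\qquad K_1=\eps^{-1}\one_{\B_{\ell_0}}K_M .
\]
By Lemma \ref{L1}(i), $K_2:L_1(\cH)\to\cY'$ has norm at most $C/(\eps\ell_0)+\ell^C$. Fix $\ell_0$ large. Given $h\in\cY'$, a Neumann series and (\ref{tr}) produce a solution of
\[
(1+D+\nu-K_2)G=h,\qquad\eps^{-1}\|G\|_{L_1(\cH)}+\|G\|_{L_0(Z)}\le C\|h\|_{\cY'} .
\]
The kernel $|\xi-\eta|^{-1}$ in Lemma \ref{L1}(ii) is square integrable on $\B_{\ell_0}$, uniformly in $\eta$. Hence $K_1G$ has norm at most $C\|h\|_{\cY'}$ in the space of Lemma \ref{L7}, and so has $\tilde G=\cT^{-1}K_1G$. By (\ref{tr}), $\|\tilde G\|_{\cY}\le C\eps^{-1}\|h\|_{\cY'}$. Moreover,
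\[
(1+D-\cV)(G+\tilde G)=h-(1-\one_\B)\cV\tilde G,
\]
and the last term is $O(\eps^\infty)\|h\|_{\cY'}$. It follows that $1+D-\cV$ has a right inverse $\mathcal P:\cY'\to\cY$ of norm at most $C/\eps$.

Insert $F=F^a+\mathcal Ph$ in (\ref{red}). The quadratic term $Q^\eps(\mathcal Ph,\mathcal Ph)$ is bounded by $C\eps^{-3}\|h\|^2_{\cY'}$. By (\ref{res}), the contraction principle gives a solution with $\|h\|_{\cY'}\le2\eps^5$. Since $2Q^\eps(\mathcal Ph,\mathcal P\,\cdot)$ has norm $O(\eps^2)$,
\begin{equation}
1+D-2Q^\eps(F,\cdot)\ \text{ has a bounded right inverse from $\cY'$ to $\cY$.}\label{onto}
\end{equation}

It remains to check the sign of $F$. Any solution of $(1+D+\tilde\nu)F=Q^+(F,F)$ in $X_0$, with $\tilde\nu\ge-1/2$, satisfies
\begin{equation}
F_-\le2\cR_{\tilde\nu}\big(\one_{F<0}\,Q^+(|F|,F_-)\big),\label{neg}
\end{equation}
by integration along characteristics. In the present case $|F-M|\le\theta(\xi)/\varrho$, where $\|\theta\|_{L_0(\R)}\le\eps^{1/2}$. So $\tilde\nu\ge1/(C\eps\varrho)$, which compensates the factor $1/(\eps\varrho)$ in the gain term. Furthermore, $F>0$ for all $y$ unless $\xi$ lies in a set $\Theta_\eps$, whose intersection with any ball has measure $o(1)$ as $\eps\to0$. With $Q^+$ denoting $\eps$ times the gain term of $Q^\eps$, (\ref{neg}) yields
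\[
\|F_-\|_{X_0}\le C\Big(\eps^{1/2}+\sup_{\eta,j}\frac{\|\one_{\Theta_\eps}Q^+(e^{-|\xi|^2/3},\delta_{\eta,j})\|_{L_0(\R)}}{w_0(\eta)}\Big)\|F_-\|_{X_0}.
\]
The supremum tends to zero, since the family in Lemma \ref{L1}(iii) is relatively compact. Hence $F\ge0$ for small $\eps$.

Fix such an $\eps$. Return to $r$ components, and define the last one as $\cR_0Q_r^+$. This gives a profile $F^0$ for the parameters $(I^0,B^0)$. It is positive by Lemma \ref{L3}.

\subsubsection{Finite degeneracy}

Let $K$ and $\cR=\cR_{\nu(F^0)}$ correspond to $F^0$. We claim that $1-\cR K$ is invertible on the invariant functions in $X_0$. If $h$ is smooth and compactly supported, the first $r-1$ components of $Kh$ are constant on each group of levels and belong to $\cY'$. By (\ref{onto}), the equation $u=\cR K(u+h)$ can be solved for these components, and it then defines the last one. Thus $(1-\cR K)(u+h)=h$. The range is dense, and the claim follows from Lemma \ref{L4}.

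Choose a smooth function $\zeta\ge-1/2$, with $0\le\zeta'\le1$ and $\zeta(z)=z$ for $z\ge-1/4$. For general $(I,B)$, let $\Phi(F)=\cR_{\zeta(\nu(F))}Q^+(F,F)$. Its directional derivative is
\[
\Phi'(F)h=\cR_{\zeta(\nu(F))}\big[2Q^+(F,h)-\zeta'(\nu(F))\nu(h)\Phi(F)\big].
\]
Let $(F,I,B)\to(F^0,I^0,B^0)$, with $F$ converging in $X_0$. The collision frequency changes by $o(1)\br{\xi}$, so $\cR_{\zeta(\nu(F))}\to\cR$ in norm from $X_{n+1}$ to $X_n$. By Lemma \ref{L1}, $\Phi(F)\to F^0$ in $X_1$, and the operator in brackets tends to $K$ in norm on $X_0$. Since $K$ maps $X_0$ into $X_1$, we obtain $\Phi'(F)\to\cR K$ in norm. Therefore
\[
F\mapsto F-(1-\cR K)^{-1}(F-\Phi(F))
\]
is a contraction of a small ball around $F^0$, for all $(I,B)$ close to $(I^0,B^0)$. Its fixed point $F=\Phi(F)$ tends to $F^0$ with the parameters.

Because $F^0$ is positive, $\one_{F<0}h\to0$ in the norm of $X_0$ for every $h\in X_0$, and hence uniformly on compact sets. By Lemma \ref{L1}(iii) and (\ref{neg}), $\|F_-\|_{X_0}\le o(1)\|F_-\|_{X_0}$. So $F\ge0$, the function $\zeta$ plays no role, and $F$ is a profile. It is positive by Lemma \ref{L3}. For small $\delta$, all the parameters (\ref{open}) are covered. This proves Theorem \ref{T1}.

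\subsection{Blow-up from localized data\label{PT2}}

We turn to Theorem \ref{T2}. No invariance is needed here.

By Lemma \ref{L4}, there are $\gamma\in(0,1/2)$ and a decomposition $X_0=X^u\oplus X^s$, preserved by $e^{\tau\mathcal A}$, with the following properties. The semigroup $e^{\tau(\mathcal A+\gamma)}$ decays exponentially on $X^s$. The space $X^u$ is finite-dimensional, and $\mathcal A+\gamma$ is positive definite on it for a suitable Euclidean norm $|\cdot|$. Denote the projections by $P^u$ and $P^s$. Since $K$ maps $X_0$ into $X_1$, the generalized eigenfunctions spanning $X^u$ belong to $X_1$.

Let $\delta>0$ be small, and let $z\in X^u$ with $|z|\le2\delta$. By the positivity of $F$ and dominated convergence, $\|(F+z)_-\|_{X_1}=o(\delta)$, uniformly in $z$. Apply to $(F+z)_+$ a cut-off and a mollifier depending only on $\delta$. This gives a bounded family of nonnegative functions $G_z\in C_c^\infty$, continuous in $z$, with
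\[
\|G_z-F-z\|_{X_1}=o(\delta).
\]
Let $t_*=e^{-\tau_0}\le\delta^2$, and let $G\ge0$ be the solution of (\ref{SS}) with $G(\tau_0)=G_z+e^{-\tau_0}M_\infty$, given by Lemma \ref{L2}. Put $\tilde h=G-F$ and $h=\tilde h-e^{-\tau}M_\infty$. Then
\begin{gather}
\partial_\tau h=\mathcal Ah+2e^{-\tau}Q(F,M_\infty)+Q(\tilde h,\tilde h),\label{h1}\\
(\partial_\tau+1+D+\nu(G))\tilde h=Q^+(G+F,\tilde h)-F\nu(\tilde h).\label{h2}
\end{gather}

Denote $W=e^{\gamma(\tau-\tau_0)}h$. Suppose that $|P^uW|\le\delta$ and $\|P^sW\|_{X_0}\le\delta$ on an interval starting at $\tau_0$. As $\nu(G)\ge0$, (\ref{h2}) and Lemma \ref{L1}(i) give $\|\tilde h\|_{L_1(C_b)}\le C\delta e^{-\gamma(\tau-\tau_0)}$. The last two terms of (\ref{h1}) are then bounded in $X_0$ by $C\delta^2e^{-\gamma(\tau-\tau_0)}$. It follows that $\|P^sW\|_{X_0}=o(\delta)$, and that $|P^uW|$ has a positive derivative whenever it equals $\delta$. By Lemma \ref{L2}, the solution therefore exists and satisfies both bounds until the first time $\tau(z)\ge\tau_0$ at which $|P^uW|\ge\delta$.

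Suppose that $\tau(z)$ is finite for all $z$. It is then continuous, since the exit is transversal. The direction of $P^uW(\tau(z))$ defines a continuous map from the ball $|z|\le2\delta$ to the unit sphere of $X^u$. On the boundary $\tau(z)=\tau_0$, and the map is close to $z/|z|$. This contradicts Brouwer's theorem. Hence $\tau(z)=\infty$ for some $z$, and (\ref{conv}) holds with $G_0=G_z$. This proves Theorem \ref{T2}.

\section{Appendix}

Here Lemma \ref{L5} is proven. The gap $E$ makes the heat capacity large, so that the flow is almost isothermal. The gap $H$ puts a small corner into the function $T(e)$. Crossing this corner just before the sonic point moves the solution onto a trajectory that is smooth there.

Take $J_*=\kappa E^2/4$. The parameters are chosen in the order $\kappa$ small, $E$ large, $H$ large. We use the fact that the strong stable and unstable manifolds of equilibria are smooth, and depend smoothly on the equilibrium and continuously on the vector field \cite{HPS}.

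\medskip\textbf{I. The coefficients.}
Let $G_T$ be the centered Gaussian of temperature $T$. For $U=0$, conservation of energy shows that the molecules removed by $S(\hM,\hM)$ leave with the velocity distribution
\begin{multline}
\frac{4\pi}{q^2}\sum_{i,j,l}\mu_i\mu_j\mu_le^{-(J_*+J_l)/T}G_T(\xi)\\
\times\int G_T(\xi_*)\big(|\g|^2+4(J_*+J_l-J_i-J_j)\big)_+^{1/2}d\xi_* .\label{em}
\end{multline}
Its integrals against $1$ and $|\xi|^2/2+J_*-3T/2-\bar J$ are $a$ and $b$. By rescaling $R$, both may be divided by any positive constant.

First omit the level $J_1$, and mark the resulting functions by an index $E$. Then
\[
e=\frac32(T-1)+\frac E2\tanh\frac{E(T-1)}{2T},
\]
so $E^2(T_E(e)-1)/4\to e$ as $E\to\infty$. For bounded $e$, the only factor in (\ref{em}) whose relative variation does not tend to zero is $\exp(-J_*/T)$, and $b_E/a_E\sim J_*$. With the normalization $b_E(0)=1$,
\begin{equation}
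(T_E,a_E,b_E)\to(1,0,\exp(\kappa e))\ \text{ in }C^\infty_{\rm loc},\qquad T_E(0)=1,\quad T_E'>0.\label{limE}
\end{equation}

Now fix $E$ and let $H\to\infty$, with $e$ bounded. Let $n=\exp(H/T-H)/q$ be the population of the level $J_1$, and let $\hat e=T_E^{-1}(T)$. Then $e=\hat e-n(H+\bar J_E)$. Hence $n=O(1/H)$ and $\hat e\to e_+$. Since $n$ decreases with $T$, also $0\le d\hat e/de\le1/(1-n)$ and $|dn/de|\le1/H$. Where $e<0$, use $Hn$ as the variable; then $T\to1$ and $e+Hn\to0$ with all derivatives. The terms of (\ref{em}) with an index equal to $1$ are exponentially small. Therefore $(T,a,b)$ converges to
\[
(T_E,a_E,b_E)(e)\ \text{ for }e\ge0,\qquad\big(1,\,a_E(0),\,1-ea_E(0)\big)\ \text{ for }e\le0 .
\]
The convergence is locally uniform, and holds with all derivatives away from $e=0$. We call this the case $H=\infty$, and its two smooth pieces the upper and the lower system.

Below, $o(1)$ refers to $E\to\infty$, uniformly for $H(E)\le H\le\infty$. By the above, on bounded sets $T-1$, $T_e$, $a$, $a_e$, and $b-\exp(\kappa e_+)$ are $o(1)$, while $b_e$ is bounded.

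\medskip\textbf{II. The radial equations.}
Denote $m=s^2RV$, $h=e+T+V^2/2$, and $\chi=3-V'-2V/s$. The last equation of (\ref{euler}) reads $Ve'=T\chi-Rb$, and the system is equivalent to
\begin{gather}
(\log m)'=\frac{2-Ra}V,\qquad h'=V+\frac{T(1+Ra)-Rb}V,\label{mh}\\
\Delta\,(V'-1)=\mathcal N,\label{V}
\end{gather}
where
\[
\Delta=c^2-V^2,\qquad\mathcal N=c^2(2-2V/s)-T(1+Ra)-T_eRb .
\]
Where $\Delta\ne0$, (\ref{V}) may be replaced by an equation that does not contain $T_e$, namely
\begin{equation}
(V+T/V)'=1-T(2-Ra-2V/s)/V^2.\label{Y}
\end{equation}

Near the origin, use $P=R(V^2+T)$, $j=RV/s$, and $h$. Then
\[
sP'=s^2j(3-Ra-2V/s),\qquad sj'=R(2-Ra)-3j .
\]
Together with (\ref{mh}), this is a smooth autonomous system for $(s^2,P,j,h)$ in the time $\log s$. Its equilibria at $s=0$ form a curve, given by $3V/s=2-Ra$ and $Rb=T(1+Ra)$, and parametrized by $e_0=e(0)$. The eigenvalue in the direction of $s^2$ is $2$. If $e_0$ stays away from zero, the Jacobian in $(P,j,h)$ has rank two, and its eigenvalues have real parts at most $o(1)$.

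The strong unstable manifolds thus give a family of solutions that are smooth in $s^2$. Near the origin, this family converges in $C^1$ with respect to $e_0$ as $E\to\infty$. Moreover, a $C^3$ solution of the linearized system is, in these variables, a null vector of the Jacobian plus $O(s)$. As all the exponents have real part less than one, it is a multiple of the derivative of the family with respect to $e_0$.

\medskip\textbf{III. The isothermal limit.}
For $T=1$ and $a=0$, equation (\ref{V}) becomes
\[
(1-V^2)(V'-1)=1-2V/s .
\]
The point $(s,V)=(2,1)$ is a node. The slopes of its slow and fast eigendirections are $\lambda_-$ and $\lambda_+$, where $\lambda_\pm=(3\pm\sqrt5)/4$.

The solution $V_0=2s/3+O(s^3)$ from the origin cannot reach $1$ at any $s<2$, since $V_0'$ would tend to $-\infty$. The function $\underline V=2s/3-s^2/12$ is a strict subsolution on $(0,2)$; the required inequality reduces to $(6-s)(2+s)(1+\underline V)>12$. Hence $\underline V<V_0<1$ on $(0,2)$, and $V_0$ enters the node with a slope at most $1/3$. This slope must be $\lambda_-$.

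The density $R_0$ with $R_0(0)=1$ satisfies $(\log R_0)'=V_0(1-V_0')$. So $\log R_0(2)\ge\int_0^2\underline V\,ds-1/2=11/18$, and
\begin{equation}
R_0(2)>1.835,\qquad\chi(2)=2-\lambda_-<1.81 .\label{num}
\end{equation}

Let $V_+$ be the smooth solution through the node with slope $\lambda_+$. For $s>2$ it satisfies $V_+'>1$, hence $V_+>s-1$, and therefore $V_+'-1=O(s^{-2})$.

Along $V_0$, with $b=\exp(\kappa e_+)$, we have $R=R_0/b(e_0)$ and
\[
V_0e'=\chi-R_0\,b(e)/b(e_0).
\]
Since $b$ is nondecreasing, $|e-e_0|\le\int_0^2|\chi-R_0|/V_0\,ds$. By continuity, $e(2)=0$ for some value $e_0=\bar e$, bounded uniformly in $\kappa$. For small $\kappa$, (\ref{num}) gives $R(2)>1.83$, and so $e'(2)<0$.

We also have $\bar e\ne0$ for small $\kappa>0$. To see this, consider the solution with $e_0=0$ and $\kappa=0$. If $e(2)\ne0$, this persists for small $\kappa$. If $e(2)=0$, then $e>0$ just before $s=2$, and every $\kappa>0$ makes $e(2)$ strictly negative. Fix $\kappa$ accordingly.

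\medskip\textbf{IV. Approach to the node.}
Fix $s_1<2$ close to $2$. Let $e_0$ range over a neighborhood of $\bar e$, so small that $e(s_1)>0$ in the isothermal limit. By (\ref{mh}) and (\ref{Y}), the solutions converge to that limit on $[0,s_1]$.

Let $H=\infty$, and follow the upper system from $s_1$. Differentiating (\ref{V}) gives
\[
\Delta V''=2(V'-\lambda_-)(V'-\lambda_+)+O(|s-2|+|V-1|)+o(1).
\]
Hence $|V'-\lambda_-|\le1/100$ as long as $\Delta>0$. By (\ref{num}), $e'\le-1/C$ there, and $V^2-T$ increases at a definite rate. It vanishes at a point $s_\sharp=2+o(1)$, at which $\Delta=TT_e$ is still positive. At this point (\ref{V}) reduces to
\begin{equation}
T(1-2V/s-Ra)=-T_eVe'>0 .\label{sign}
\end{equation}

Let a dot denote the derivative with respect to $e_0$, or a difference quotient if $H=\infty$. We claim that, up to $s_1$ for all $H$ and up to $s_\sharp$ for $H=\infty$,
\begin{equation}
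\dot V=o(1),\qquad-C\le\dot m/m\le o(1),\qquad1/C\le\dot e\le C.\label{var}
\end{equation}
Near the origin, the limiting values are $\dot V=0$, $\dot m/m\in\{0,-\kappa\}$, and $\dot e=1$. In (\ref{Y}) the dependence on $m$ and $h$ is $o(1)$, so $\dot V=o(1)$ up to $s_1$. Beyond $s_1$, (\ref{V}) gives
\begin{equation}
\Delta\dot V'=\big(-2/s+2V(V'-1)+o(1)\big)\dot V+o(1)\dot m+o(1)\dot h .\label{dV}
\end{equation}
The coefficient of $\dot V$ is less than $-2$, so $|\dot V|\le|\dot V(s_1)|+o(1)\sup(|\dot m|+|\dot h|)$. On both intervals, (\ref{mh}) now gives $(\dot m/m)'=o(1)$, $\dot h=\dot e+o(1)$, and
\[
\dot h'=-\frac{R}{V}\Big(b\,\frac{\dot m}m+b_e\dot e\Big)+o(1)\ge-C|\dot h|-o(1).
\]
This proves (\ref{var}).

\medskip\textbf{V. Crossing the node.}
Multiply the lower system by $\Delta$, and regard it as a vector field in $(s,V,m,h)$. Its equilibria $\Delta=\mathcal N=0$ form a surface, with nonzero eigenvalues $-2\lambda_\pm+o(1)$. The strong stable curve of each equilibrium is a smooth graph over $s$. It is thus a solution that crosses the sonic point smoothly, with $(V-c)'=\lambda_++o(1)$. These curves form a hypersurface $\Sigma=\{V=\phi(s,m,h)\}$, where $\phi=V_+(s)+o(1)$ in $C^1$.

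Let $H=\infty$. If $e(s_\sharp)\le0$, let $s_c\in(s_1,s_\sharp]$ be the point where $e=0$, and let $\Psi(e_0)$ be the value of $V-\phi$ at $s_c$. For a fixed $e_0<\bar e$, the point $s_c$ stays away from $2$, and $\Psi>0$ because $V_0>V_+$ there.

As $e_0$ increases, $s_c$ reaches $s_\sharp$ at a value $\bar e+o(1)$. Then $T=V=1$, and (\ref{sign}) says that $\mathcal N>0$ for the lower system. On $\{V=1\}$, the functions $\mathcal N$ and $1-\phi$ vanish on the same surface; the first increases with $s$ and the second decreases. Hence $\Psi<0$ at this value.

It follows that $\Psi$ has a zero with $s_c<s_\sharp$. By (\ref{var}), $\dot s_c=-\dot e/e'\ge1/C$, and so
\[
\dot\Psi=\big(V'-V_+'+o(1)\big)\dot s_c+o(1)<0 .
\]
This holds for every variation at $s_1$ that satisfies (\ref{var}).

At the zero, continue the solution along $\Sigma$ to a point $s_2>s_c$ before the sonic point. On $[s_1,s_2]$ it is strictly subsonic, and it crosses $e=0$ once, transversally. For finite $H$, the system (\ref{mh}), (\ref{Y}) is uniformly Lipschitz there, and it converges in $C^1$ away from $e=0$. By dominated convergence in the variational equation, the flow maps from $s_1$ to $s_2$ converge in $C^1$ as $H\to\infty$. From $s_2$ until beyond the sonic point $e<0$, so the hypersurfaces $\Sigma$ for finite $H$ exist and converge in $C^1$ as well.

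Consequently, for large finite $H$ there is an $e_0$ whose solution lies on $\Sigma$, and whose derivative with respect to $e_0$ is not tangent to $\Sigma$.

\medskip\textbf{VI. Conclusion.}
Beyond the sonic point, the equations for $(sR,V-s,e)$ are regular in the variable $1/s$, up to and including $1/s=0$. They involve no second derivative of $T$, so they are uniformly close to the isothermal equations, which are Lipschitz. The isothermal solution with $V=V_+$ extends to $1/s=0$. Indeed, $\chi=O(1/s)$, so $sR$ has a positive limit and $e$ is bounded. Our solution therefore extends to $1/s=0$ and remains supersonic. This proves (a) and (b).

At $s_*$, the linearized equation (\ref{dV}) has the form
\[
(s-s_*)\dot V'=\alpha(s)\dot V+O(|\dot m|+|\dot h|),\qquad\alpha(s_*)=\lambda_-/\lambda_++o(1)\in(0,1),
\]
while the equations for $\dot m$ and $\dot h$ are regular. Suppose that a $C^1$ solution has $\dot m(s_*)=\dot h(s_*)=0$. Then $\dot V(s_*)=0$, and on a small interval $\sup|\dot V'|\le\alpha_1\sup|\dot V'|$ with $\alpha_1<1$. So the solution vanishes. The $C^1$ solutions near $s_*$ thus form a space of dimension two, which must be the space of variations tangent to $\Sigma$.

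By II, a radial solution of class $C^3(\R^3)$ is a multiple of the derivative with respect to $e_0$. By V, that derivative is not tangent to $\Sigma$. The multiple is therefore zero, which proves (c).\ \rule{0.5em}{0.5em}

\end{document}
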